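\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}\newcommand{\fii}{\mathfrak i}\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}\newcommand{\tW}{\widetilde W}
\newcommand{\eps}{\varepsilon}\newcommand{\Wm}{W^{\mathrm{mic}}}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}

\title{Serre weights of wildly ramified representations and singular supports}
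\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all modular Serre weights of a generic mod $p$ Galois representation on a definite unitary group of any rank, under Taylor--Wiles hypotheses. The local representations at $p$ need not be semisimple, and $p$ may ramify. The answer is given by the singular supports of intersection cohomology sheaves on the affine flag variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime. The weight part of Serre's conjecture predicts the weights in which a mod $p$ Galois representation is modular from its restrictions $\rhobar$ to decomposition groups at $p$. In dimension two, where it is a theorem \cite{GLS}, the answer depends on the extension class of $\rhobar$. In dimension $n$, Herzig \cite{Her} proposed a set of weights $W^?(\rhobar)$ for semisimple $\rhobar$; see also \cite{GHS}.

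Le, Le Hung and Levin \cite{LLL} proved that the modular weights lie in $W^?(\rhobar^{\mathrm{ss}})$ when $p$ is unramified and $\rhobar$ is $(6n-2)$-generic. They remarked that a smaller set should be correct for non-semisimple $\rhobar$, but had no explicit candidate. With Morra, they later lowered the genericity to $2n+1$ \cite{DLdec}, allowed ramification \cite{Ext}, and proved equality for sufficiently generic tame $\rhobar$ \cite{MLM}. Bhatt, Gee and Kisin \cite{BGK} obtained an upper bound with no genericity condition. These upper bounds see only $\rhobar^{\mathrm{ss}}$. For wild $\rhobar$ the exact answer is known when $n=3$ \cite{Wild,BLL}. For larger $n$ it is expected to be governed by the Breuil--M\'ezard cycles constructed in \cite{MLM,FLH}. We compute these cycles in terms of Schubert varieties and determine the modular weights for all $n$.

Let $F$ be an imaginary CM field such that $F/F^+$ is unramified at all finite places and split above $p$. Let $\mathbf G/F^+$ be a unitary group in $n\ge2$ variables, compact at infinity and quasi-split at all finite places. Let $U^p=\prod U_{\mathfrak q}$ be a tame level, hyperspecial at inert places. Let $\rbar:G_F\to\GL_n(\overline\F_p)$ be modular of level $U^p$, and let $W(\rbar)$ be its set of modular Serre weights, as in \cite[\S4.2]{LLL}. For each place $\fp\mid p$ of $F^+$, let $e_\fp$ be its ramification index and $\rhobar_\fp$ the restriction of $\rbar$ at a chosen place above $\fp$.

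The recipe has three ingredients; the notation is explained in \S\ref{sec:not} and \S\ref{sec:back}.
\begin{itemize}
\item A Serre weight inside an alcove is written $F_{(x,\omega)}$, where $x$ is a restricted element of the affine Weyl group and $\omega$ lies in the lowest $p$-alcove.
\item Let $O_y$ be the $L^+G$-orbits on the affine flag variety $\Fl$. Let $m(x,y)\ge0$ be the multiplicity of the conormal variety of $O_y$ in the characteristic cycle of $\IC(\overline O_x,\overline\F_p)$.
\item When $e=1$, let $\cX_y\subset\Fl_\Z\times\mathbb A^n_\Z$ be the Zariski closure of the locus of $(g,a)$, with $g\in O_y$ and $a$ generic diagonal, on which $g^{-1}ag+g^{-1}v\frac{dg}{dv}\in v^{-1}\operatorname{Lie}I$. For $e>1$ see \S\ref{sec:cyc}. Let $\cX_y(\omega)$ be the fiber over $\omega$ mod $p$.
\end{itemize}

\begin{defn}\label{def:W}
$\Wm(\rhobar)$ is the set of $F_{(x,\omega)}$ such that the \'etale $\varphi$-module of $\rhobar$ has a Frobenius matrix $v^\omega g$ with $g\in\cX_y(\omega)$ for some $y$ with $m(x,y)\neq0$.
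\end{defn}

\begin{thm}\label{thm:main}
Assume that $\rbar|_{G_{F(\zeta_p)}}$ is irreducible and that each $\rhobar_\fp$ is $4e_\fp n$-generic. Then
\[
\rbar\text{ is modular of weight }\textstyle\bigotimes_{\fp\mid p}V_\fp\iff V_\fp\in\Wm(\rhobar_\fp)\text{ for all }\fp\mid p.
\]
\end{thm}

For $e=1$ and large $p$ the recipe can be read from the set $W^g(\rhobar)$ of weights whose component of the Emerton--Gee stack contains $\rhobar$. Write $\nu^+$ for the dominant conjugate of $\nu$.

\begin{thm}\label{thm:geom}
There is a constant $p_0(n)$ such that the following hold for $p\ge p_0(n)$, $K/\Q_p$ unramified and $\rhobar$ a $4n$-generic representation of $G_K$.
\begin{enumerate}
\item $F_{(x,\omega)}\in\Wm(\rhobar)$ if and only if $m(x,t_{\nu^+}y)\ne0$ for some $F_{(y,\omega+\nu)}\in W^g(\rhobar)$. The numbers $m$ may be computed with rational coefficients.
\item If $n\le3$, then $\Wm(\rhobar)=W^g(\rhobar)$.
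\item If $n=4$, then $\Wm(\rhobar)$ consists of the weights obtained as follows. Take $F(\lambda)\in W^g(\rhobar)$, and replace any number of the $\lambda_j$ lying in the lowest alcove by the linked weights in the highest restricted alcove.
\end{enumerate}
\end{thm}

For example, a general point of a generic lowest alcove component for $\GL_4/\Q_p$ has exactly two modular weights.

\begin{rmk}
We have not been able to remove the genericity hypothesis. The Taylor--Wiles hypothesis and the conditions on $F$, $\mathbf G$ and $U^p$ away from $p$ are absent from the upper bound of \cite{LLL}; we use them for both implications. The constant $p_0(n)$ is not explicit, and plays no role in Theorem \ref{thm:main}.
\end{rmk}

Characteristic cycles were first related to Galois deformation spaces by Breuil, Hellmann and Schraen \cite{BHS}. The closest work to ours is that of Feng and Le Hung \cite{FLH}. They obtain Breuil--M\'ezard cycles from microlocal supports on an affine Springer fiber, transport the homology classes along a deformation parameter $\eps$, and compare classes by torus localization. We take from them the parameter $\eps$ and the use of localization. For $e=1$, Propositions \ref{prop:def} and \ref{prop:BM} are forms of their results.

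A homology class determines a set of weights only once it is expanded in irreducible components, and components can break under deformation. Our main geometric result, Proposition \ref{prop:rigid}, is that here they do not. Its proof uses a symplectic form on a two-dimensional local ring and Matsumoto's theorem on $K_2$. Ginzburg's limit formula then produces the numbers $m(x,y)$. For the global step we need patched modules with full support. For this we prove potential diagonalizability, by connecting Kisin modules as in \cite{KisFlat} and approximating period matrices with a density theorem of Colmez.

After background in \S\ref{sec:back}, we treat the geometry in \S\ref{sec:geo} and the $p$-adic Hodge theory in \S\ref{sec:local}. The two theorems are proved in \S\ref{sec:main}.

\subsection{Notation and conventions}\label{sec:not}

Let $K/\Q_p$ be finite, with ramification index $e$ and residue field $k$ of degree $f$. Fix a uniformizer $\pi_K$, with Eisenstein polynomial $E_K(v)$ and Kummer extension $K_\infty$. Put
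\[
h=e(n-1),\qquad d=n(n-1)/2.
\]
We assume $p>4en^2$, which our genericity hypothesis forces. The coefficient field $E\supset\cO\ni\varpi$, with residue field $\F$, is enlarged when necessary. Hodge--Tate weights and inertial types are normalized as in \cite{LLL}. Index the embeddings $k\to\F$ by $j\in\Z/f$, with $\sigma_j^p=\sigma_{j-1}$.

Let $G=\GL_n^{\Z/f}$, with upper triangular Borel $B=TN$, opposite Borel $B^-=TN^-$, Weyl group $W$ and weight lattice $X$. Put $\eta_j=(n-1,\dots,0)$ and $\pi(x)_j=x_{j-1}$. Let $L^+G\subset LG$ be the loop groups in the variable $v$. Let $I$ be the Iwahori subgroup which is \emph{lower} triangular mod $v$, with pro-unipotent radical $I_1$ and Lie algebra $\fii$, and let $\Fl=LG/I$. We write
\[
\varphi(g)_j=g_{j-1}(v^p),\qquad g'=v\,dg/dv,\qquad \deg g=(\val\det g_j)_j .
\]
\emph{Twisted conjugation} by $\gamma$ is $g\mapsto\varphi(\gamma)g\gamma^{-1}$. Put $|\nu|=\max_\alpha\langle\nu,\alpha\rangle$, and $|g|=|\nu|$ if $g\in L^+Gv^\nu L^+G$. Then $|g^{-1}|=|g|$ and $|g_1g_2|\le|g_1|+|g_2|$. We also use this notation with fractional powers of $v$.

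\section{Background}\label{sec:back}

\subsection{Affine Weyl group}

Embed $\tW=X\rtimes W$ in $LG$ by $t_\nu=v^\nu$, and let $W_a\subset\tW$ be the affine Weyl group. Let $A_0$ be the alcove $0<\langle u,\alpha\rangle<1$ ($\alpha>0$). For rational $u\in\overline A_0$ the group $v^{-u}Iv^u$ is integral. Let $\tW^+\supset\tW_1\supset\Omega$ be the sets of $y$ such that $y(A_0)$ is dominant, restricted, or equal to $A_0$. Elements of $\tW_1$ satisfy $|y|\le n-1$. Put $(t_\nu w)\cdot\omega=p\nu+w\omega$. Call $\omega\in X_{\mathbb R}$ \emph{$m$-deep} if $m<\langle\omega,\alpha\rangle<p-m$ for all $\alpha>0$.

For $z=t_\mu s$ there is a unique $u_z\in X_\Q$ with $z(u_z)=p\pi(u_z)$. Twisted conjugation by $\gamma\in\tW$ replaces $u_z$ by $\gamma(u_z)$. For $m\ge1$, if $\mu$ is $m$-deep then so is $pu_z$, and if $pu_z$ is $m$-deep then $\mu$ is $(m-1)$-deep. We call $z$ \emph{good} if $\mu$ is $(2h+1)$-deep.

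The $L^+G$-orbits on $\Fl$ are the $O_y=L^+GyI/I$ with $y\in\tW^+$. We have $y^{-1}L^+B^-y\subset I$, and $O_y$ is an affine bundle over $G/B^-$.

\subsection{Tame types and Serre weights}

A \emph{Frobenius matrix} of a representation of $G_K$ is the transpose of the matrix of $\varphi$ on its contravariant \'etale $\varphi$-module over $K_\infty$. It is unique up to twisted conjugation. The representation with Frobenius matrix $z\in\tW$ is tame, and we let $\tau(z)$ be the Teichm\"uller lift of its restriction to inertia. We say that $\rhobar$ is \emph{$m$-generic} if $\rhobar^{\mathrm{ss}}|_{I_K}\cong\overline\tau(t_\mu s)$ with $\mu$ $m$-deep. For $e=1$ this is the notion of \cite{LLL}.

Let $T_s\subset T(\overline\F_p)$ be the finite group with character group $X/(p\pi-s)X$. It is conjugate to a maximal torus of $\GL_n(k)$. Let $R(t_\mu s)=\sgn(s)R_{T_s}(\mu)$ be the Deligne--Lusztig character \cite{DL}. An irreducible representation of $\GL_n(K)$ containing a constituent of $R(z)$ has inertial parameter $\tau(z)$. For good $z$, the character $R(z)$ is irreducible and is the type attached to $\tau(z)$.

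Write $L(\lambda)$ and $W(\lambda)$ for the simple and Weyl modules of $G$, and $F(\lambda)=L(\lambda)|_{\GL_n(k)}$. For $x\in\tW_1$ and $0$-deep $\omega\in X$, put
\[
F_{(x,\omega)}=F(\pi(x)\cdot\omega-\eta).
\]
The presentation $(x,\omega)$ is unique up to the moves $(x\delta^{-1},\pi(\delta)\cdot\omega)$ with $\delta\in\Omega$, and $(t_\nu x,\omega-\nu)$ with $\nu$ central. So it is determined by $\deg(t_\omega x)$ up to the second move.

\begin{lemma}\label{lem:JH}
Let $F(\lambda)$ be a Jordan--H\"older factor of the reduction of an irreducible representation $\varrho$ of $\GL_n(k)$. Write $\lambda+\eta=\pi(x)\cdot\omega$ with $x\in\tW_1$ and $\omega\in p\overline A_0$. Then $\varrho$ is a constituent of some $R(t_\omega y)$ with $\deg(yt_\eta)=\deg x$ and $|y\delta|\le n-1$ for all $\delta\in\Omega$.
\end{lemma}

\begin{proof}
The projective cover of $L(\lambda)$ over the Frobenius kernel extends to $G$. Its restriction to $\GL_n(k)$ is projective and contains the projective cover of $F(\lambda)$ \cite[II.11]{Jan}, \cite{Jan81}. Its character is that of $L((p-1)\eta)$ times a $W$-invariant sum of weights $\nu=\pi(y)\cdot\omega$, with $y\in t_{-\eta}W_ax$ and $|\nu|\le(p-1)(n-1)$. The last bound forces $|y\delta|\le n-1$. By Brauer reciprocity, $\varrho$ occurs in $\mathrm{St}\cdot\sum\nu=|W|^{-1}\sum_{s,\nu}R(t_\nu s)$. Finally, $t_\nu s$ is twisted conjugate to an element of $t_\omega Wy$.
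\end{proof}

\subsection{Intersection cohomology}

Define integers $c(x,y)$, independent of the $0$-deep weight $\omega$, by
\[
[L(x\cdot\omega-\eta)]=\sum_{y\in\tW^+,\ y\le x}c(x,y)\,[W(y\cdot\omega-\eta)].
\]
For $p>n$, Bezrukavnikov and Riche \cite{BR} prove the Finkelberg--Mirkovi\'c conjecture: the extended principal block of $G$ is equivalent to the category of Iwahori-constructible perverse $\overline\F_p$-sheaves on $L^+G\backslash LG$, compatibly with the labels of simple objects. Both are highest weight categories for the Bruhat order, so standard objects correspond. Hence on $\Fl_\C$ we have
\begin{equation}\label{eq:FM}
[\IC(\overline O_x,\overline\F_p)]=\sum_yc(x,y)\,[j_{y!}\overline\F_p[\dim O_y]].
\end{equation}
The $m(x,y)$ are dimensions of normal Morse groups of a perverse sheaf, so they are nonnegative \cite[\S10.3]{KS}.

\section{Affine Springer fibers}\label{sec:geo}

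In this section $G=\GL_n$; everything extends to products. For $\xi\in\operatorname{Lie}T[\![v]\!]$ and a scalar $\eps$, put
\[
\xi^g=g^{-1}\xi g+\eps g^{-1}g' .
\]
If $\eps$ is not mentioned, it is $1$. Call $(\xi,\eps)$ \emph{$c$-regular} if $\langle\xi(0),\alpha\rangle+\eps m\ne0$ for all roots $\alpha$ and all integers $|m|\le c$. Let $X_y(\xi,\eps)$ be the closure of $\{gI\in O_y:\xi^g\in v^{-1}\fii\}$.

\subsection{Localization}

A $T$-stable cycle $Z$ on $\Fl$ has a class in the localized equivariant Chow group \cite{Bri}. This is a finite combination $\loc Z$ of the fixed points $[y]$, $y\in\tW$, with rational functions as coefficients. It is unchanged by specialization. At a smooth point of $Z$, the coefficient is the inverse of the product of the tangent weights. Put
\[
\Delta=\prod_{\alpha>0}\alpha,\qquad\mathfrak d=\sum_{w\in W}\sgn(w)[t_{w\eta}]\in\Z[\tW].
\]

\begin{lemma}\label{lem:loc}
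Let $a$ be constant and $c$-regular, over any field. The locus of $gI$ with $|g|\le c$ and $a^g\in v^{-e}\fii$ has dimension at most $ed$, and $\loc$ is injective on its cycles of dimension $ed$.
\end{lemma}

\begin{proof}
On the cell $IyI/I$, the locus is the zero scheme of the vector field $v^e(v\,d/dv+a)$. Its linearization at $y$ sends the root vector $E_\alpha v^m$ to $\pm(\langle a,\alpha\rangle+m)E_\alpha v^{m+e}$. At most one of $\pm\alpha$ occurs in the tangent space, with $m$ in a subinterval of $[0,c]$. So the kernel has dimension at most $ed$.

The locus is stable under $T$ and loop rotation, which together contract the cell to $y$. Thus its intersection with the cell has dimension at most $ed$, and in case of equality is irreducible and smooth at $y$. Given a nonzero cycle, take a maximal cell contributing to it. The coefficient of $\loc$ at its fixed point is nonzero.
\end{proof}

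\subsection{Components do not break}

Fix a rational $u\in A_0$. For $y\in\tW_1$ and $\alpha>0$ put $c_\alpha=\lfloor\langle y(u),\alpha\rangle\rfloor$. Then $0\le c_\alpha\le n-2$, and $c_\alpha=0$ for simple $\alpha$. Each $g\in LB\,yI$ factors uniquely as
\begin{equation}\label{eq:gauss}
g=b\,\ell\,y,\qquad b\in LB,\quad\ell\in LN^-,
\end{equation}
and $\val\ell_{-\alpha}\ge-c_\alpha$. Let $\zeta$ be the strictly upper triangular part of $\xi^b$. Then $\xi^g\in v^{-1}\fii$ if and only if $\val\zeta_\alpha\ge c_\alpha$ for all $\alpha>0$. We call the coefficients of $v^{-c_\alpha}$ in $\ell_{-\alpha}$ and of $v^{c_\alpha}$ in $\zeta_\alpha$ the $2d$ \emph{leading coordinates} of $g$.

Every $w\in\tW$ is $t_\lambda y$ with $y\in\tW_1$, uniquely up to the center. Let $C_w^\circ(\xi,\eps)$ be the locus $\xi^g\in v^{-1}\fii$ in $v^\lambda L^+N\,yI/I$, and let $C_w(\xi,\eps)$ be its closure.

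\begin{lemma}\label{lem:comp}
Let $(\xi,\eps)$ be $(3n-3)$-regular, and let $w=t_\lambda y$ satisfy $|w|\le n-1$.
\begin{enumerate}
\item $C_w^\circ$ is irreducible of dimension $d$, and smooth over the space of $(\xi,\eps)$. The leading coordinates of a generic matrix above it are algebraically independent.
\item On $C_w^\circ$, the $i$-th row of $gv^u$ has valuation at least $\lambda_i+y(u)_n$, with equality generically. The generic point lies in $O_{t_{\lambda^+}y}$.
\item If $g\in LN\,wI$, $|g|\le n-1$ and $\xi^g\in v^{-1}\fii$, then $gI\in C_w^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\lambda|\le2n-2$, the element $\chi=\xi+\eps\lambda$ is $(n-1)$-regular. For $g=v^\lambda\mathsf n y$ with $\mathsf n\in LN$, we have
\begin{equation}\label{eq:ode}
\eps\mathsf n'+[\chi,\mathsf n]=\mathsf n\zeta .
\end{equation}
Solving entry by entry shows that $\mathsf n\mapsto\zeta$ is an isomorphism from $L^+N$ to $\operatorname{Lie}N[\![v]\!]$ modulo $v^n$. The stabilizer of $yI$ in $L^+N$ is given by $\val\mathsf n_\alpha>c_\alpha$, and $\ell$ can be varied freely. This proves (1).

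The inequality in (2) is clear. If $\zeta(0)$ is the sum of the simple root vectors, then $\mathsf n_{ik}\equiv\mathsf n_{in}\prod_{l>k}(\chi_i-\chi_l)$ mod $v$, and $\mathsf n_{in}$ is a unit. This gives the equality. It also shows, by Vandermonde, that all $r\times r$ minors in the last $r$ columns of $\mathsf n$ are units. So generically $\mathsf nyI\in sL^+N\,yI$ for every $s\in W$. Taking $\lambda=s\lambda^+$ gives the last assertion of (2).

In (3), write $gI=v^\lambda\mathsf nyI$. The point $wI$ lies in the closure of the $T$-orbit of $gI$, so $v^\lambda\mathsf nv^{-\lambda}\in gIw^{-1}$ has valuation at least $1-n$. Suppose $\mathsf n_{ik}$ has a pole, with $k-i$ minimal. Since $\zeta$ is integral, \eqref{eq:ode} gives $\xi_i(0)-\xi_k(0)+\eps m=0$ with $m=\val\mathsf n_{ik}+\lambda_i-\lambda_k\in[1-n,2n-2]$. This contradicts regularity.
\end{proof}

On an orbit $O_y$, the condition $\xi^g\in v^{-1}\fii$ is the vanishing of a section of the relative tangent bundle over $G/B^-$. So all its components have dimension at least $d$. By Lemma \ref{lem:comp}, for $y\in\tW_1$ and dominant $\lambda$ with $|t_\lambda y|\le n-1$,
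\begin{equation}\label{eq:orbit}
X_{t_\lambda y}(\xi,\eps)=\bigcup_{\nu\in W\lambda}C_{t_\nu y}(\xi,\eps).
\end{equation}

Let $\mathfrak B$ be the smooth connected complex variety of $(3n-3)$-regular pairs $(\xi,\eps)$, with $\xi$ polynomial of degree less than a large fixed bound.

\begin{prop}\label{prop:rigid}
Let $C_w$ be a component occurring in \eqref{eq:orbit}. The closure of the family $C_w^\circ$ in $\Fl\times\mathfrak B$ has fiber $C_w(\xi,\eps)$, with multiplicity one, over every point of $\mathfrak B$. In particular $\loc X_y(\xi,\eps)$ is constant on $\mathfrak B$ when $|y|\le n-1$.
\end{prop}

\begin{proof}
A component of the fiber over a closed point has dimension at least $d$. By Lemma \ref{lem:comp} it is some $C_{t_\lambda y}$. Write $w=t_{\lambda_1}y_1$. We must show that $w=t_\lambda y$; multiplicity one then follows from smoothness.

Choose a field $\kappa\supset\C$ and a point $(g,\xi,\eps)$ over $\kappa[\![t]\!]$ which lies in $C_w^\circ$ over $\kappa(\!(t)\!)$ and is a generic matrix above $C_{t_\lambda y}$ at $t=0$. Put $S=\kappa[\![t,v]\!]$ and $\mathcal F=\operatorname{Frac}S$, so that $g\in\GL_n(S[1/v])$. Choose commuting derivations $D_1,\dots,D_{2d}$ of $\kappa/\C$ dual to the leading coordinates of $g|_{t=0}$, and put $D_0=t\,d/dt$. They act on $S$ and kill $v$. Differential forms below are regarded as forms on the span of the $D_i$.

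The factorization \eqref{eq:gauss} exists over $\mathcal F$ for both $y$ and $y_1$. Put
\[
\theta_y=\tr(\zeta\,d\ell\,\ell^{-1}),
\]
and define $\theta_{y_1}$ in the same way. These are pullbacks of the Liouville form on $T^*N^-$.

\emph{Step 1: up to logarithmic terms, $\theta_y$ is regular.} Let $\mathcal L$ be the $\Q$-span of the forms $(f_1'/f_1)\,d\log f_2$ with $f_i\in\mathcal F^\times$. The formula
\[
\vartheta(g_1,g_2)=\tr(g_1^{-1}g_1'\,dg_2\,g_2^{-1})
\]
defines a $2$-cocycle on the stable group $\mathrm{SL}(\mathcal F)$, with values in $1$-forms. Embedding $\GL_n$ by $g\mapsto\operatorname{diag}(g,\det g^{-1})$ changes $\vartheta$ only by elements of $\mathcal L$.

Modulo $\mathcal L$, the cocycle vanishes on the triangular and on the monomial subgroups. So the associated central extension kills all Steinberg symbols. These generate $K_2(\mathcal F)$, and therefore the extension splits \cite[\S\S5, 9, 11]{Mil}. This gives a function $\beta$ with
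\[
\beta(g_1g_2)\equiv\beta(g_1)+\beta(g_2)+\vartheta(g_1,g_2)\pmod{\mathcal L}.
\]
On the triangular and monomial subgroups $\beta$ is a homomorphism to a $\Q$-vector space. It vanishes there, because root elements and diagonal elements are products of commutators in these groups. As $dy=0$, we get $\beta(g)\equiv\vartheta(b,\ell)$.

The ring $S[1/v]$ is Euclidean by Weierstrass division, so $g$ is stably a product of elementary matrices over it. Hence $\beta(g)$ is represented by a form $\beta_0$ with values in $S[1/v]$. Put $\theta=\tr(\xi\,dg\,g^{-1})+\eps\beta_0$. From
\[
\tr(\xi\,dg\,g^{-1})=\tr(\xi\,db\,b^{-1})+\theta_y-\eps\vartheta(b,\ell)
\]
we deduce
\begin{equation}\label{eq:log}
\theta-\theta_y\in\eps\mathcal L+\textstyle\sum_i\xi_i\,d\log\mathcal F^\times ,
\end{equation}
and likewise for $y_1$. The right side has no pole along $v=0$. Neither has $\theta_{y_1}$, since $g$ lies in $C_w^\circ$ over $\kappa(\!(t)\!)$. So $\theta$ takes values in $S$.

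\emph{Step 2: a conserved form.} For irrational $r>0$, consider the monomial valuation on $\mathcal F$ giving $t$ value $1$ and $v$ value $r$. Its residue field is $\kappa$. Its valuation ring and maximal ideal $\mathfrak m_r$ are stable under the $D_i$, and logarithmic derivatives are integral. The elements $\eps$, $\xi_i$ and $f_1'/f_1$ are congruent to complex numbers modulo $\mathfrak m_r$. So \eqref{eq:log} gives $d\theta_y\equiv d\theta$ mod $\mathfrak m_r$. By Step 1, this reduction is the constant term of $d\theta$, which does not depend on $r$.

For small $r$, the entries of $\ell$ and $\zeta$ have the same leading terms as their values at $t=0$. The reduction is then a Liouville symplectic form in the leading coordinates. Hence, for \emph{every} $r$, the reduction of $d\theta_y$ is nondegenerate on $D_1,\dots,D_{2d}$ and has $D_0$ in its kernel.

\emph{Step 3: conclusion.} As $T^*N^-$ has dimension $2d$, it follows that $D_0(\ell,\zeta)=\sum_{i\ge1}a_iD_i(\ell,\zeta)$ with $a_i\in\mathfrak m_r$. Thus $D_0\log\ell_{-\alpha}\in\mathfrak m_r$, which says that the leading monomial of $\ell_{-\alpha}$ is a pure power $v^{m(r)}$. The valuation $rm(r)$ extends continuously to all $r>0$, so $m(r)$ is constant. For small $r$ it is $-c_\alpha$. For large $r$ it is the $v$-adic valuation over $\kappa(\!(t)\!)$.

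So $g\in LB\,yI$ over $\kappa(\!(t)\!)$, and we may take $y_1=y$. Valuations of rows can only increase under specialization, so Lemma \ref{lem:comp}(2) gives $\lambda_{1,i}\le\lambda_i$ for all $i$. Comparing determinants gives $\lambda_1=\lambda$.
\end{proof}

\subsection{The cycles of Serre weights}\label{sec:cyc}

\begin{prop}\label{prop:CC}
For $x\in\tW_1$ and $(\xi,\eps)\in\mathfrak B$,
\[
\sum_ym(x,y)\loc X_y(\xi,\eps)=\frac1\Delta\sum_yc(x,y)\sum_{w\in W}\sgn(w)[wy].
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:rigid} we may take $\eps=0$ and $\xi$ generic. For $q\in\C$ put
\[
\Lambda_y^q=\{(gI,\xi)\in O_y\times M_n(\C[\![v]\!]):g^{-1}\xi g+qg^{-1}dg/dv\in v^{-1}\fii\}.
\]
Under the residue pairing, $\Lambda_y^0$ is the conormal bundle of $O_y$. (For a smooth ambient variety, scale $g$ to be integral and pull back to $M_n(\C[v]/v^m)$ with $m\gg0$. The covector is then $g^{-1}\xi$.)

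Regard $(\xi,q)$ as a linear form on the Lie algebra of the determinant central extension of $LG$. It vanishes on $M_n(\C[\![v]\!])$, and the expression defining $\Lambda^q_y$ is the coadjoint action \cite[\S4.3]{PS}. If $y=wt_\nu$, the transformed form restricts to the character $q\nu$ of $\fii$.

Consider the function $\gamma\hat yic\mapsto c\,\nu(i)$ on the preimage of $O_y$, where $\gamma\in L^+G$, $i\in I$ and $c$ is central. It is a rational section $s$ of a line bundle on $\overline O_y$. In a local trivialization, $\Lambda_y^q=\Lambda_y^0+q\,d\log s$, up to $q$ times a regular form. Each boundary divisor corresponds to the reflection in a positive affine root of level $m\ge1$. A computation in the corresponding $\mathrm{SL}_2$ shows that $s$ has order $\pm m$ along the root curve, with a sign independent of the divisor. Since $\overline O_y$ is normal, $s$ or $s^{-1}$ cuts out the boundary.

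Ginzburg's theorem \cite[Theorem 3.2]{Gin} now says that $\lim_{q\to0}\Lambda_y^q$ is the characteristic cycle of $j_{y*}\C[\dim O_y]$, equivalently of $j_{y!}\C[\dim O_y]$.

Diagonal matrices are transversal to the gauge action of $L^+G$ near a regular $\xi$ and $q=0$. So we may restrict this limit to a generic diagonal $\xi$. There the conormal varieties restrict to the $X_y(\xi,0)$. For $q\ne0$, the variety $\Lambda_y^q$ restricts to $\exp(-q^{-1}\int\xi\,dv)\,GyI/I\cong G/B^-$, whose class is $\Delta^{-1}\sum_w\sgn(w)[wy]$. Now apply \eqref{eq:FM}.
\end{proof}

We now define $\cX_y$ for any $e$, when $|y|\le n-1$. Work over $\Q(a)$ with $a=(a_1,\dots,a_n)$. In the Beilinson--Drinfeld flag variety with points $0,t,\dots,(e-1)t$ and Iwahori level at $0$, impose the following conditions. At $0$, we ask that $g\in X_y(a,1)$. At each other point, we ask that $g$ have elementary divisors $\eta$ and that $a^g$ have at most a simple pole. The resulting variety is $T$-equivariantly isomorphic to $X_y(a,1)\times(G/B^-)^{e-1}$. Its limit at $t=0$ is an effective cycle on $\Fl$, and $\cX_y$ is the closure of this cycle over $\Z[a]$.

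On $\cX_y$ we have $|g|\le h$ and $a^g\in v^{-e}\fii$. If $\omega$ is $h$-deep, Lemma \ref{lem:loc} shows that the fiber $\cX_y(\omega)$ is a proper intersection. So the intersection cycle $[\cX_y(\omega)]$ is effective, with support the whole fiber \cite[Proposition 7.1]{Ful}. Put
\[
Z_{x,\omega}=v^\omega\sum_ym(x,y)\,[\cX_y(\omega)].
\]
This cycle is effective, and Proposition \ref{prop:CC} gives
\begin{equation}\label{eq:Zx}
\Delta^e\loc Z_{x,\omega}=\mathfrak d^{e-1}\sum_yc(x,y)\sum_{w\in W}\sgn(w)[t_\omega wy].
\end{equation}
Changing the presentation $(x,\omega)$ by $\delta\in\Omega$ changes $Z_{x,\omega}$ by twisted conjugation by $\delta$. The central move does not change it.

\section{Local results}\label{sec:local}

\subsection{\'Etale $\varphi$-modules}

Let $LG^{[0,h]}$ be the locus where $g$ and $v^hg^{-1}$ are integral. The next lemma is a variant of results in \cite[\S3.2]{LLL} and \cite[\S5]{MLM}.

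\begin{lemma}\label{lem:rig}
Let $\omega_1,\omega_2\in X$ be $(2h+1)$-deep, and suppose $\varphi(\gamma)v^{\omega_1}g_1\gamma^{-1}=v^{\omega_2}g_2$.
\begin{enumerate}
\item Over $\F$, if $|g_i|\le h$, then $\gamma\in\Omega I$.
\item Over an Artinian local $\F$-algebra, if $g_i\in LG^{[0,h]}$ and the $v^{\omega_i}g_i$ have the same reduction, then $\gamma\in I$.
\item In either case, $I_1$ acts simply transitively on $v^{\omega_1}g_1I_1$ by twisted conjugation.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v^{-\omega_2}\varphi(\gamma)v^{\omega_1}=g_2\gamma g_1^{-1}$.

In (1), this gives $(p-1)|\gamma|\le|\omega_1|+|\omega_2|+2h<2(p-1)$, so $|\gamma|\le1$. Let $\gamma\in IyI$. Since $v^{-\omega_i}\varphi(I)v^{\omega_i}\subset L^+G$, we get $|\pi(y)\cdot\omega_1-\omega_2|\le2h+1$. So these two weights lie in the same alcove, and $y\in\Omega$.

In (2), the entries of $\omega_1-\omega_2$ lie in $[-h,h]$. Let $m$ be the least exponent of $v$ occurring in $\gamma$. Each entry of $\varphi(\gamma)$ satisfies
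\[
\val\varphi(\gamma)_{ik}\ge m-2h+\omega_{2,i}-\omega_{2,k}.
\]
This gives first $m\ge0$, and then $v\mid\gamma_{ik}$ for $i<k$. The same applies to $\gamma^{-1}$.

For (3), let $\gamma\in I_1$. Then $g_1^{-1}v^{-\omega_1}\varphi(\gamma)v^{\omega_1}g_1\equiv1$ mod $v^2$. If $\gamma\equiv1$ mod $v^m$, this congruence holds mod $v^{p(m-1)+2}$. The claim follows by successive approximation.
\end{proof}

\subsection{Genericity conditions}

For $e=1$, part (2) of the next lemma is essentially due to Enns \cite{Enns}.

\begin{lemma}\label{lem:depth}
Let $\rhobar$ be $m$-generic, with $m\ge h+2$.
\begin{enumerate}
\item If $F_{(x,\omega)}\in\Wm(\rhobar)$, then $\omega$ is $(m-h-2)$-deep.
\item Let $z=t_\mu s$ with $u_z\in\overline A_0$. If $\rhobar$ has a potentially semistable lift of type $(\eta,\tau(z))$, then $\mu$ is $(m-h-2)$-deep.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\rhobar$ has a Frobenius matrix $v^{p\pi u}Cv^{-u}$, with $u\in\overline A_0$ rational and $|C|\le c\le p-1$. We claim that $pu$ is $(m-c-1)$-deep.

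The bound on $C$ is a closed condition on the basis modulo $I$, and $\Fl$ is ind-proper. Degenerating along a cocharacter, we may therefore assume that $\rhobar$ is semisimple. Then some $\gamma\in IyI$ twisted conjugates our matrix to $Dz_0$, with $D\in T(\F)$, $z_0=t_{\mu_0}s_0$ and $pu_{z_0}$ $m$-deep. The matrix $\gamma_1=v^{-u_{z_0}}\gamma v^u$ satisfies $\varphi(\gamma_1)=Ds_0\gamma_1C^{-1}$. Hence $|y(u)-u_{z_0}|=|\gamma_1|\le c/(p-1)$, and the claim follows.

For (1), take $p\pi u=\omega$ and $c=h+1$. For (2), take $u=u_z$ and $c=h$. After an unramified extension of $K$, which does not affect depth, we can take for $C$ the reduced Frobenius matrix in an eigenbasis of the Kisin module with descent data.
\end{proof}

\subsection{Deformation rings}

From now on $\rhobar$ is $4en$-generic, so the cyclotomic character is not a constituent of $\operatorname{ad}\rhobar$. Consider finite length $\cO[G_K]$-modules whose constituents are among those of $\rhobar$. Between simple ones, restriction to $G_{K_\infty}$ is bijective on $\operatorname{Hom}$ and injective on $\operatorname{Ext}^1$ \cite[Lemma 5.4.2]{GLS}. By d\'evissage:
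\begin{itemize}
\item[$(*)$] Restriction is fully faithful on such modules, and their $G_{K_\infty}$-submodules are $G_K$-stable.
\end{itemize}
In particular, the lifting space of $\rhobar$ is closed in the lifting functor $\mathcal D$ of $\rhobar|_{G_{K_\infty}}$.

Fix a basis of the \'etale $\varphi$-module of $\rhobar$, with Frobenius matrix $B_0$. Let $Y$ be a $T$-stable closed formal subscheme of $\Fl_\F$ at $B_0I$, contained in $zLG^{[0,h]}/I$ for some good $z$. Let $D(Y)\subset\mathcal D$ consist of the lifts with a lifted basis whose Frobenius matrix lies over $Y$. By Lemma \ref{lem:rig}, the choice of such a basis modulo $I_1$ is a formal $T$-torsor over $D(Y)$, and this torsor is formally smooth over $Y$. So $Y\mapsto D(Y)$ is injective and preserves components and multiplicities, even as $z$ varies. We extend $D$ linearly to cycles, taking germs at $B_0I$.

Write $R^\tau$ for the potentially crystalline lifting ring of $\rhobar$ of type $(\eta,\tau)$.

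\begin{prop}\label{prop:def}
Let $z=t_\mu s$ be good and $\tau=\tau(z)$. There is an effective cycle $Z_z$ of dimension $efd$, supported on the points $v^\mu gI$ with $g\in LG^{[0,h]}$ and $\mu^g\in v^{-e}\fii$, such that:
\begin{enumerate}
\item $\Delta^e\loc Z_z=\mathfrak d^e[z]$.
\item If $R^\tau\ne0$, then $\rhobar$ has a Frobenius matrix over $Z_z$. For any such matrix $B_0$, the cycle of $R^\tau/\varpi$ is $D(Z_z)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Kisin modules.} Consider matrices $A$ such that $A$ and $E_K^{n-1}A^{-1}$ are integral and lower triangular mod $v$, modulo right multiplication by $I$. Let $M$ be the closure over $\cO$ of the locus $M^\circ$ where $A$ has elementary divisors $\eta$ at each root of $E_K$.

An eigenbasis identifies Kisin modules with descent data of type $\tau$ with such matrices, and the associated \'etale $\varphi$-module has Frobenius matrix $zA$; see \cite[\S3.2]{LLL}, and \cite[\S3]{Ext} for ramified $K$. A lift of type $(\eta,\tau)$ gives a point of $M$. So $R^\tau=0$ unless $\rhobar$ has a matrix $B_0=zA_0$ with $A_0\in M(\F)$. Fix one.

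Let $U$ be the completed local ring at $A_0$ of the $T$-torsor over $M$ obtained by dividing only by $I_1$. Lift its universal point to a matrix $A$. Lemma \ref{lem:rig} and flatness show that the lifts with Frobenius matrix over $zM$ form a closed subfunctor of $\mathcal D$. It agrees with $\operatorname{Spf}U$ up to formal variables, and modulo $\varpi$ this is the correspondence $D$.

\emph{Step 2: monodromy.} The matrix $\mathcal N$ of the connection compatible with Frobenius is the unique solution, lower triangular mod $v$, of
\[
\mathcal N=\mathfrak a^A,\qquad\mathfrak a=s^{-1}(\mu)+p\,z^{-1}\varphi(\mathcal N)z .
\]
By Kisin's criterion \cite[\S1.3]{KisF} (see also \cite[\S7.1]{MLM}), a point of $U$ in a finite flat $\cO$-algebra comes rationally from a potentially crystalline representation exactly when $\mathcal N$ has at most simple poles along $E_K$. By $(*)$, the lattice is then $G_K$-stable and lifts $\rhobar$.

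By \cite[Theorem 3.3.8]{KisPSS}, potentially crystalline lifting rings have regular generic fiber, of dimension $n^2$ plus that of the flag variety. So over $M^\circ$ the monodromy locus is regular and corresponds to $R^\tau[1/p]$. Off $M^\circ$ the Hodge--Tate weights are irregular, and the locus has smaller dimension.

Let $a$ be the constant diagonal solution of $a=s^{-1}(\mu+p\pi a)$, and let $\mathcal A=U[\![v,v^e/p]\!]$. Then $A^{-1}\in p^{1-n}M_n(\mathcal A)$. Suppose that $\mathcal N-a\in p^{1-n}M_n(\mathcal A)$ is strictly lower triangular mod $v$. As $\mu$ is $(2h+1)$-deep,
\[
\mathfrak a-a\in p^{1-n}v^{2h+2}M_n(U[\![v,v^{ep}/p]\!]).
\]
This implies the same supposition for $\mathfrak a^A$. So the estimate holds for the true solution, by iteration from $\mathcal N=a$. Modulo $E_K^{n-1}$, the element $v^{2h}$ is divisible by $p^n$ and $v^{ep}/p$ is divisible by $p$. Hence
\[
\mathfrak a\equiv a+v\,c(A)\pmod{E_K^{n-1}},
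\]
where $c(A)$ is a polynomial matrix of degree less than $h$ with coefficients in $pU$.

\emph{Step 3: cycles.} Let $\mathbb V$ be the affine space over $\cO$ of polynomial matrices $c$ of degree less than $h$. Let $\mathcal M\subset M\times\mathbb V$ be the closure of the locus in $M^\circ\times\mathbb V_E$ where $(a+vc)^A$ has at most simple poles along $E_K$. Trivializing the connection at each root of $E_K$ shows that this locus is a bundle over $\mathbb V_E$, with fiber a product of $ef$ flag varieties of $\GL_n$.

On $\mathcal M$, the matrix $E_K\cdot(a+vc)^A$ is integral and lower triangular mod $v$. By Lemma \ref{lem:loc}, the intersection of $\mathcal M$ with $\varpi=c=0$ is therefore proper. Let $Z_z$ be $z$ times the intersection cycle.

The sequences $(\varpi,c)$ and $(\varpi,c-c(A))$ generate the same ideal. By associativity of intersection multiplicities, we can compute $Z_z$ in two ways. In each, all components of the first intersection are $\cO$-flat, by properness, and meet $M^\circ$, by dimension.

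If we first impose $c=0$, we obtain the flat closure of a product of flag varieties. Its fixed points specialize to the $v^{\sum w_i\eta}$, which gives (1). If we first impose $c=c(A)$, Step 2 shows that we obtain the cycle of $R^\tau$, each component with multiplicity one. This gives (2).
\end{proof}

\subsection{Potential diagonalizability}

\begin{prop}\label{prop:PD}
Every potentially crystalline $\rho:G_K\to\GL_n(\cO)$ is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}.
\end{prop}

\begin{proof}
The property does not depend on the lattice \cite[Lemma 1.4.1]{BLGGT}. After twisting and enlarging $K$ and $E$, we may assume that $\rho$ is crystalline with trivial reduction and with Hodge--Tate weights $\lambda=(\lambda_\kappa)_{\kappa:K\to E}$ in $[0,r]$.

\emph{Step 1: period data.} Let $A$ be a geometrically integral affinoid $E$-algebra, and put $B_A^+=\varprojlim(B^+_{\mathrm{dR}}/t^m)\widehat\otimes A$. A \emph{period datum} over $A$ is a pair $g\in\GL_n(B_A^+)$, $Y\in gt^\lambda\GL_n(B_A^+)$ such that, at each closed point $x$,
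\[
Y_x\in\GL_n(B_{\mathrm{cris}}\otimes E_x),\qquad\varphi(Y_x)Y_x^{-1}\in\GL_n(K_0\otimes E_x).
\]
Call it \emph{algebraic} if $g\in\GL_n(K'\otimes A)$ for a finite extension $K'/K$. In that case, for $\sigma\in G_{K'}$, the matrix $Y^{-1}\sigma(Y)$ lies in $\GL_n(B_A^+)$ and is pointwise $\varphi$-invariant. So it lies in $\GL_n(A)$. We get a continuous family of crystalline representations of weight $\lambda$.

On an open subgroup this family takes values in $1+\varpi M_n(A^\circ)$. It then defines a map from a crystalline lifting ring of the trivial representation to the domain $A$. So if one member is potentially diagonalizable, all are.

\emph{Step 2: approximation.} By the fundamental exact sequence \cite{Fon}, the map $B_{\mathrm{cris}}^{\varphi=1}\cap t^{-r}B^+_{\mathrm{dR}}\to t^{-r}B^+_{\mathrm{dR}}/B^+_{\mathrm{dR}}$ has a continuous linear section. Let $H$ be its image. Given a period datum, put $\Lambda=Y(B_A^+)^n$ and $\Lambda_0=t^r(B_A^+)^n$. There is a decomposition of Banach spaces
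\[
t^{-r}\Lambda/\Lambda_0=Y(H\widehat\otimes A)^n\oplus\Lambda/\Lambda_0 .
\]
If $g_1$ is close to $g$ modulo $t^r$, we may replace the last summand by $g_1g^{-1}\Lambda/\Lambda_0$. So there is a unique $Z\in1+M_n(H\widehat\otimes A)$ such that the columns of $YZ$ lie in $g_1g^{-1}\Lambda$, and $Z$ is close to $1$. Its determinant lies in $B_A^+$ and is pointwise $\varphi$-invariant. It is thus an element of $A$ close to $1$, and so a unit. Hence $(YZ,g_1)$ is a period datum. This construction commutes with specialization.

By Colmez \cite{Col}, $\overline K$ is dense in $B^+_{\mathrm{dR}}$, so $g_1$ can be taken algebraic. Over a field, two close algebraic choices are joined by $(1-S)g_1+Sg_2$ over $E\langle S\rangle$. By Step 1, potential diagonalizability of the resulting representation does not depend on the choice. If it holds, we call the datum \emph{diagonalizable}. This property is constant in families over $A$.

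It is also independent of $g$. Indeed, another choice $gk$ is joined to $g$ by $g(1-S+Sk)$. This is a family over the unit disc, with small discs removed around the zeros of its determinant mod $t$.

\emph{Step 3: data from Kisin modules.} Let $R=\cO\langle S\rangle$. Let $P\in M_n((W(k)\otimes R)[\![v]\!])$ be such that $E_K^rP^{-1}$ is integral and
\[
P\equiv\varphi(\overline V)\overline V^{-1}\pmod\varpi\quad\text{for some }\overline V\in LG(\F[S]).
\]
Suppose that $P$ has type $\lambda$ at $S=0$ and $S=1$, meaning that its elementary divisors at $v=\kappa(\pi_K)$ are $\lambda_\kappa$. It then has type $\lambda$ on a connected affinoid subdomain $\operatorname{Sp}A$ of the disc containing $0$ and $1$.

Send $v$ to $[\pi_K^\flat]\in A_{\inf}$. The map $\varphi-1$ is surjective on $\C_p^\flat\langle S\rangle\otimes\F$, where $\varphi$ fixes $S$. So $\overline V$ lifts, $\varpi$-adically, to an invertible solution of $\varphi(V)=PV$. Modulo $\varpi$, integrality of $\varphi(w)-Pw$ forces integrality of $w$, by comparing norms. By d\'evissage, $V$ has entries in $A_{\inf}\widehat\otimes R$.

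Let $\mathfrak t\in A_{\inf}$ be the usual solution of $\varphi(\mathfrak t)=pE_K(v)E_K(0)^{-1}\mathfrak t$. It is a unit in $B^+_{\mathrm{dR}}$ and in $B_{\mathrm{cris}}$. The same argument shows that $\mathfrak t^rV^{-1}$ is integral.

Put $b=P|_{v=0}$ and $\Xi=\lim_m(\varphi^m(b)\cdots b)^{-1}\varphi^m(P)\cdots P$. This converges for $|v|<1$, and $\varphi(\Xi)$ is invertible along $E_K$ \cite[\S1.2]{KisF}. The matrix
\[
Y=\Xi V=b^{-1}\varphi(\Xi)PV
\]
satisfies $\varphi(Y)=bY$. Since $A$ is a principal ideal domain, $Y$ is part of a period datum over $A$. For the Kisin module of $\rho$, the matrix $Y$ is the crystalline comparison isomorphism \cite[1.2.8, 2.1.5]{KisF}. So that datum is algebraic and gives back $\rho$.

\emph{Step 4: connecting Kisin modules.} Write each $\lambda_\kappa$ as a sum of fundamental coweights $\omega_i$, and put $\pi_i=\kappa(\pi_K)$ for the corresponding $\kappa$. By properness of convolution, a matrix over $\cO$ of type $\lambda$ factors as
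\[
P=k_0\prod_i(v-\pi_i)^{\omega_i}k_i,\qquad k_i\in L^+G .
\]
Let $\mathcal C$ be the projective variety of lattices $\overline V$ in the trivial \'etale $\varphi$-module, together with the chain of lattices given by such a factorization modulo $\varpi$. Every point of $\mathcal C$ has a lift of type $\lambda$: lift the $k_i$ generically.

A map $\mathbb A^1\to\mathcal C$ is given by matrices $k_i$ over $\F[S]$. These lift to $R$ with any prescribed lifts at $S=0,1$. By Steps 2 and 3, diagonalizability depends only on the point of $\mathcal C$, and is constant along such maps.

As in \cite[\S3.2]{LLL}, the diagonal torus acts on $\mathcal C$. A generic cocharacter joins the point of $\rho$ to a fixed point. There $\overline P=v^\nu$, with $\nu_j$ in the convex hull of the Weyl orbit of $\sum_{\kappa\mid j}\lambda_\kappa$.

Now replace $K$ by $K'=K(\pi_K^{1/m})$. This substitutes $v^m$ for $v$ and does not change period data. For sufficiently divisible $m$, there are permutations $w_{\kappa'}$ with $m\nu_j=\sum_{\kappa'\mid j}w_{\kappa'}\lambda_{\kappa'}$. The diagonal matrix
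\[
\prod_{\kappa'}(v-\kappa'(\pi_{K'}))^{w_{\kappa'}\lambda_{\kappa'}}
\]
lifts $v^{m\nu}$. It gives a sum of crystalline characters, so its datum is diagonalizable.

It remains to join two chains over the same lattice. They lie in one fiber of a convolution morphism, which is connected because affine Schubert varieties for $\GL_n$ are normal. This fiber is projective with finitely many torus fixed points. So any two of its points are joined by a chain of closures of $\mathbb G_m$-orbits.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Combinatorics of weights and types}

\begin{prop}\label{prop:BM}
Let $z=t_\mu s$ be good. Every Jordan--H\"older factor of $\overline{R(z)}$ has a presentation $(x,\omega)$ with $|\omega-\mu|\le n-1$ and $\deg(t_\omega x)=\deg(zt_\eta)$. With these presentations,
\[
Z_z=\sum[\overline{R(z)}:F_{(x,\omega)}]\,Z_{x,\omega}.
\]
\end{prop}

\begin{proof}
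By Lemma \ref{lem:JH} and disjointness of Deligne--Lusztig characters, $z$ is twisted conjugate to $z_1=t_\omega y$. We have $|u_{z_1}|<2$, so $|p\pi u_{z_1}-\omega|<n+1$. Also $pu_{z_1}$ is at distance more than $2h+1$ from every wall. Hence $u_{z_1}\in A_0$, and the conjugating element lies in $\Omega$. After changing the presentation, $z=z_1$. This proves the first assertion.

By Lemma \ref{lem:loc}, with $a=\mu$ and $c=2h$, it suffices to compare $\Delta^e\loc$ of the two sides. For a virtual Brauer character $V$ and for $b\in\Z[\tW]$, define functions on $\tW$ by
\[
e_V(t_\nu w)=\sgn(w)\langle V\mathfrak d^e,\nu\rangle_{T_w},\qquad(\Sigma b)(z_1)=\sum_{\gamma\in\tW}\sgn(\gamma)^e\,b(\varphi(\gamma)z_1\gamma^{-1}).
\]
Here $\mathfrak d$ is viewed as the Weyl denominator, and $\sgn(\gamma)$ is the sign of the image of $\gamma$ in $W$.

The function $\mathfrak d$ vanishes on non-regular elements. So the Deligne--Lusztig character formula on regular semisimple elements gives $e_{R(z)}=\Sigma(\mathfrak d^e[z])$. For $\lambda+\eta=\pi(y)\cdot\omega$, Weyl's character formula and twisted conjugation by $y$ give
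\[
e_{W(\lambda)}=\Sigma\Big(\mathfrak d^{e-1}\sum_w\sgn(w)[t_{\lambda+\eta}w]\Big)=\Sigma\Big(\mathfrak d^{e-1}\sum_w\sgn(w)[t_\omega wy]\Big).
\]
By \eqref{eq:Zx} and Proposition \ref{prop:def}(1), the difference $b$ of the two sides satisfies $\Sigma b=0$.

Now $b$ is supported on elements $z_1=t_\mu y$ of a fixed degree with $|y|\le2h$. All of these have $u_{z_1}\in A_0$. A twisted conjugation between two of them is by an element of $\Omega$ of degree zero, hence is trivial. So $\Sigma b=b$ on this set, and $b=0$.
\end{proof}

\begin{prop}\label{prop:local}
Let $\rhobar$ be $4en$-generic. There are effective cycles $\mathcal Z_\sigma$ on the mod $\varpi$ lifting space of $\rhobar$, nonzero exactly for $\sigma\in\Wm(\rhobar)$, with the following property. Let $\varrho$ be an irreducible representation of $\GL_n(k)$, with inertial parameter $\tau$. Then one of the following holds.
\begin{enumerate}
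\item $\varrho=R(z)$ with $z$ good, and $\sum_\sigma[\overline\varrho:\sigma]\mathcal Z_\sigma$ is the cycle of $R^\tau/\varpi$.
\item This sum is zero, and $\rhobar$ has no potentially semistable lift of type $(\eta,\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $4en-h-2\ge(2h+1)+(n-1)$. Suppose $\rhobar$ has no Frobenius matrix $B_0=v^{\omega_0}g_0$ with $\omega_0$ $(2h+1)$-deep and $|g_0|\le h$. Then Lemma \ref{lem:depth} and Proposition \ref{prop:def} show that there are no weights and no lifts. So we may fix such a $B_0$.

Let $\sigma\in\Wm(\rhobar)$. By Lemmas \ref{lem:depth} and \ref{lem:rig}, it has a presentation $(x,\omega)$ such that $B_0I$ lies on $Z_{x,\omega}$. This presentation is determined by $\deg B_0$, up to the central move. By Lemma \ref{lem:JH}, any $\varrho$ containing $\sigma$ is $R(z)$ with $z$ good and $\deg(zt_{e\eta})=\deg B_0$. By Proposition \ref{prop:BM}, $Z_{x,\omega}\le Z_z$. So we can put $\mathcal Z_\sigma=D(Z_{x,\omega})\ne0$. For all other $\sigma$ put $\mathcal Z_\sigma=0$.

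Next suppose that a lift of type $(\eta,\tau)$ exists. By Lemma \ref{lem:depth}, $\varrho=R(z)$, and every choice of $z$ with $u_z\in\overline A_0$ is good. In particular $\tau$ is multiplicity free, so the lift is potentially crystalline. By Proposition \ref{prop:def} and Lemma \ref{lem:rig}, we can again arrange that $\deg(zt_{e\eta})=\deg B_0$.

So if (2) fails, $\varrho=R(z)$ for a good $z$ of this degree. By Lemma \ref{lem:rig}, $\rhobar$ has a Frobenius matrix over one of the cycles in Proposition \ref{prop:BM} if and only if $B_0I$ lies on that cycle. Applying $D$ to that proposition, and using Proposition \ref{prop:def}(2), gives (1).
\end{proof}

\subsection{Weight elimination and modularity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Genericity gives $p>2(n+1)$ and $[F(\zeta_p):F]>n$. So $\rbar(G_{F(\zeta_p)})$ is adequate, and $\mathbf G(F^+)$ has no element of order $p$. Let $\mathcal S$ be the set of places prime to $p$ where $U^p$ is not hyperspecial.

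We apply Taylor--Wiles--Kisin patching at level $U^p$ (\cite[\S5.5]{EG}, \cite[\S\S2, 4]{Six}). It gives a power series ring $R^p$ over the product of the lifting rings at $\mathcal S$. It also gives an exact functor $M_\infty$ from finitely generated $\cO[\prod_\fp\GL_n(k_\fp)]$-modules to finite modules over $R^p\widehat\otimes\widehat\bigotimes_\fp R^\square_{\rhobar_\fp}$, with these properties.
\begin{enumerate}
\item[(a)] For a Serre weight $V$, the module $M_\infty(V)$ is nonzero if and only if $V\in W(\rbar)$. In that case its cycle is nonzero.
\item[(b)] For a lattice $\varrho^\circ$ in an irreducible $\bigotimes\varrho_\fp$, the module $M_\infty(\varrho^\circ)$ is supported on potentially semistable lifts of types $(\eta,\tau_\fp)$. If all $\varrho_\fp$ are good, it is $\cO$-flat and maximal Cohen--Macaulay, or zero, over $R(\tau)=R^p\widehat\otimes\widehat\bigotimes R^{\tau_\fp}$.
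\item[(c)] At a point coming from an automorphic lift of $\rbar$, the fiber of $M_\infty(\varrho^\circ)[1/p]$ is dual to the corresponding Hecke eigenspace of level $U^p$ and type $\varrho$.
\end{enumerate}

Since $\rbar$ is modular, it has an automorphic lift with Hodge--Tate weights $\eta$ and tame types. This lift is potentially crystalline by Proposition \ref{prop:local}, and potentially diagonalizable by Proposition \ref{prop:PD}. Under our hypotheses, \cite[Theorem 4.4.1]{BLGGT} then gives automorphic lifts on any prescribed components at $\mathcal S$ and any prescribed potentially diagonalizable components of regular weight at $p$. By Proposition \ref{prop:PD} again, every component of $R(\tau)[1/p]$ contains the point of a cuspidal representation $\Pi$.

The local components of $\Pi$ are generic, so this point is smooth \cite[Lemma 1.3.2]{BLGGT}, and $M_\infty(\varrho^\circ)$ is free there. By (c) and Labesse's descent and multiplicity one theorems \cite[Th\'eor\`emes 5.4, 5.9]{Lab}, its rank is $\prod_{\mathfrak q\in\mathcal S}\dim\Pi_{\mathfrak q}^{U_{\mathfrak q}}$. For generic $\Pi_{\mathfrak q}$, this dimension depends only on the inertial type together with the monodromy operator. These are constant on the smooth points of a component \cite[Lemma 1.3.4]{BLGGT}. So the rank depends only on the component of $R^p$. It depends neither on $\tau$ nor on the components at $p$.

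Let $\mathfrak c$ be the reduction mod $\varpi$ of the cycle on $R^p$ with these ranks as multiplicities. It is nonzero because $\rbar$ is modular. By (b) and Proposition \ref{prop:local}, the two additive maps given on Serre weights $V=\bigotimes V_\fp$ by
\[
V\mapsto\text{cycle of }M_\infty(V),\qquad V\mapsto\mathfrak c\times\prod_\fp\mathcal Z_{V_\fp}
\]
agree on the reduction of every irreducible representation in characteristic zero. These reductions span the Grothendieck group, so the two maps are equal. The theorem follows from (a).
\end{proof}

\subsection{Geometric weights}

Let $e=1$. By \cite[Theorem 7.4.2]{MLM}, a weight $F_{(y,\omega)}$ lies in $W^g(\rhobar)$ exactly when $\rhobar$ has a Frobenius matrix over $v^\omega C_y(\omega,1)$. We use only this description of $W^g(\rhobar)$.

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Up to the center, only finitely many $x$ and $y$ occur for $\GL_n$. So for large $p$ the $m(x,y)$ agree with their values for rational coefficients.

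Consider the $(3n-3)$-regular locus in $\mathbb A^n_\Z$. The set of points over which $C_w^\circ$ is dense in the fiber of its closure is constructible. By Proposition \ref{prop:rigid} it contains all points of characteristic zero, and hence all points of large characteristic. By Lemma \ref{lem:depth}, only $(3n-1)$-deep $\omega$ occur in $\Wm(\rhobar)$. For these, \eqref{eq:orbit} gives
\[
Z_{x,\omega}=\sum_{y,\nu}m(x,t_{\nu^+}y)\,\big[v^{\omega+\nu}C_y(\omega+\nu,1)\big],
\]
where $(y,\nu)\in\tW_1\times X$ is taken modulo the center. This proves (1), and also gives every multiplicity in the Breuil--M\'ezard cycle.

For (2) and (3) we compute $m(x,y)$. Modulo $\Omega$, the restricted elements are $1$ for $n=2$, and $1,s_0$ for $n=3$. For $n=4$ they are
\[
1,\quad s_0,\quad s_0s_1,\quad s_0s_3,\quad s_0s_1s_3,\quad s_0s_1s_3s_2 .
\]
Near its base point, $L^+G\backslash\overline{L^+GxI}$ is a cone of nilpotent matrices of rank at most one. It is smooth except in the last two cases. There it is the cone over $\mathbb P^1\times\mathbb P^1$, respectively over
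\[
Q=\{x_2y_2+x_3y_3=0\}\subset\mathbb P^2\times\mathbb P^2 .
\]
The only singularity of $Q$ is a node. At a threefold node, the Euler obstruction and the dimension of the stalk of $\IC$ are both $2$. So nodes contribute nothing to the characteristic cycle.

The threefold $Q$ has a small resolution which is a $\mathbb P^1$-bundle over a Hirzebruch surface, with even Betti numbers $1,3,3,1$. So the stalk of $\IC$ at the vertex of its cone has dimension $1+2=3$. A general hyperplane section of $Q$ is a del Pezzo surface of degree $6$, with Euler characteristic $6$. So the Euler obstruction at the vertex is $8-6=2$. Therefore $m(s_0s_1s_3s_2,1)=3-2=1$, and this is the only nonzero $m(x,y)$ with $y\ne x$. Parts (2) and (3) now follow from (1).
\end{proof}

\end{document}
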